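# The eigenvector condition number of i.i.d. matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the matrix of unit eigenvectors of an $N\times N$ real or complex matrix $X$ with independent, identically distributed entries has operator norm $N^{o(1)}$. For complex entries with a bounded density we conclude that the eigenvector condition number of $X$ is $N^{3/4+o(1)}$. The lower bound needs no density and covers random sign matrices. The main step is a norm bound for an integral over $z$ of resolvents of the Hermitization of $X-z$, which we derive from their decorrelation at distinct values of $z$.

## 1. Introduction

Let $X$ be an $N\times N$ matrix with independent, identically distributed (i.i.d.) centered entries of variance $1/N$. Its eigenvalues fill the unit disk and are understood down to the scale of their spacing. Much less is known about its eigenvectors as a basis. The quality of this basis is measured by the *eigenvector condition number*
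$$\kappa_V:=\inf\{\|V\|\|V^{-1}\|: V^{-1}XV\text{ is diagonal}\},\qquad \inf\emptyset:=\infty .$$
This is the constant in the Bauer–Fike perturbation theorem, and it governs the error made in computing $f(X)$ by diagonalization [12].

A simple eigenvalue $\sigma$ with unit left and right eigenvectors $\mathbf l,\mathbf r$ has its own condition number $\kappa(\sigma):=|\mathbf l^*\mathbf r|^{-1}\le\kappa_V$. Two questions arise. How large is $\kappa_V$? Is it determined by the worst eigenvalue, or by a collective near-dependence of many eigenvectors?

**Theorem 1.1 (Informal statement).** *For any i.i.d. matrix with simple spectrum, $\kappa_V$ agrees with $\max_\sigma\kappa(\sigma)$ up to a factor $N^{o(1)}$. For complex entries with a bounded density, both are $N^{3/4+o(1)}$.*

For Gaussian entries, the law of an individual $\kappa(\sigma)$ was found by Bourgade and Dubach [5] and by Fyodorov [14], after the work of Chalker and Mehlig [8]. In the complex bulk, $\kappa(\sigma)/\sqrt N$ has a tail of order $x^{-4}$, which suggests the exponent $3/4$. For general entries, bulk eigenvalues satisfy $\kappa(\sigma)\ge N^{1/2-o(1)}$ [9].

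Upper bounds on $\kappa_V$ have relied on the inequality $\kappa_V^2\le N\sum_\sigma\kappa(\sigma)^2$. It gives $N^{3/2}$ for complex Gaussian entries [3], and $N^{3/2+o(1)}$ for complex entries with a bounded density by the estimates of Erdős and Ji [13]. One can do better with the optimal bound $|\mathbf r_i^*\mathbf r_j|\le N^{-1/2+o(1)}|\sigma_i-\sigma_j|^{-1}$ of Cipolloni, Erdős and Xu [11]. Summing it in absolute value shows that the matrix of unit eigenvectors has norm at most $N^{1/4+o(1)}$. To our knowledge, the literature thus places $\kappa_V$ only between $N^{1/2-o(1)}$ and $N^{5/4+o(1)}$. Going further requires cancellations among the overlaps $\mathbf r_i^*\mathbf r_j$, and information on the tail of $\kappa(\sigma)$ beyond the first moment of $\kappa(\sigma)^2$.

Our starting point is the proof of hyperuniformity by Cipolloni, Erdős and Kolupaiev [10]. There an eigenvalue count is written as an integral over $z$ of resolvent traces of the Hermitization of $X-z$. The integral fluctuates little because the resolvents at $z_1$ and $z_2$ decorrelate, as quantified by a two-resolvent bound of order $|z_1-z_2|^{-2}$. We apply this mechanism to an integral *without the trace*,
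$$T\approx\int \eta\,\big((X-z)^*(X-z)+\eta^2\big)^{-1}\,\mathrm d^2z,\qquad \eta\approx N^{-1}.$$
The kernel $|z_1-z_2|^{-2}$ is integrable in the plane up to a logarithm. As a result, the quadratic variation of $T$ along the characteristics is *linear* in $T$, and we obtain $\|T\|\le N^{o(1)}$. A mean value inequality then shows that $T$ dominates $\sum_i\mathbf r_i\mathbf r_i^*$. The extreme values of $\kappa(\sigma)$ are found by resampling one row of $X$.

The method of characteristics is taken from [15, 21]. Our use of trace moments follows proofs of matrix concentration such as [16].

### Notations and conventions

We write $\langle A\rangle:=N^{-1}\operatorname{Tr}A$, and $\|A\|$, $\|A\|_2$ for the operator and Hilbert–Schmidt norms. For vectors, $x\cdot y:=\sum_i x_iy_i$ and $|x\wedge y|^2:=|x|^2|y|^2-|x^*y|^2$. The symbols $\lesssim$ and $\asymp$ hide constants independent of $N$.

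An event holds *with very high probability* (w.v.h.p.) if it fails with probability $O(N^{-D})$ for every $D$. The exponent $\xi>0$ is arbitrarily small and may change from line to line. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le N^\xi b$ w.v.h.p. for every $\xi>0$. For Hermitian matrices, $A\prec B$ means $\pm A\le N^\xi B$ in the same sense.

## 2. Main results

**Assumption 2.1.** The entries of $\sqrt N X$ are independent copies of a fixed random variable $\chi$ with $\mathbf E\chi=0$, $\mathbf E|\chi|^2=1$ and all moments finite. Either $\chi$ is real, or $\mathbf E\chi^2=0$ (the complex case).

List the eigenvalues $\sigma_i$ with multiplicity. Choose a unit right eigenvector $\mathbf r_i$ for each, and set $V:=(\mathbf r_1,\dots,\mathbf r_N)$.

**Theorem 2.2 (Norm of the eigenvector matrix).** *Under Assumption 2.1 we have $\|V\|\prec1$. Moreover, w.v.h.p., if the spectrum is simple then*
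$$\max_i\kappa(\sigma_i)\le\kappa_V\le\|V\|\|V^{-1}\|\le N^\xi\max_i\kappa(\sigma_i).\tag{2.1}$$

**Theorem 2.3 (The exponent $3/4$).** *Let Assumption 2.1 hold and fix a small $\gamma>0$.*

*(i) In both the real and the complex case, $\mathbf P(\kappa_V\ge N^{3/4-\gamma})\to1$.*

*(ii) If $\chi$ has a bounded density on $\mathbf C$, then $\mathbf P(\|V\|\|V^{-1}\|\ge N^{3/4+\gamma})\le N^{-\gamma}$ for large $N$.*

**Remark 2.4.** Both theorems concern the whole spectrum, including the edge, and assume no matching with Gaussian moments beyond the second. We do not prove (ii) for real or discrete entries. For those, (2.1) reduces it to a bound on individual eigenvalues.

## 3. Proof strategy

Fix a small $\epsilon>0$ and put $d_*:=N^{-1/2+\epsilon/2}$. For $t=1-\tau$, $\zeta\in\mathbf C$ and $\eta>0$ let
$$Y_\zeta:=\sqrt t\,X-\zeta,\qquad H_\zeta(\eta):=(Y_\zeta^*Y_\zeta+\eta^2)^{-1},\qquad \widetilde H_\zeta(\eta):=(Y_\zeta Y_\zeta^*+\eta^2)^{-1}.$$
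We drop arguments that are clear from the context. The resolvent of the Hermitization of $Y$ is
$$G:=\begin{pmatrix}-\mathrm i\eta&Y\\Y^*&-\mathrm i\eta\end{pmatrix}^{-1}=\begin{pmatrix}\mathrm i\eta\widetilde H&YH\\HY^*&\mathrm i\eta H\end{pmatrix}.$$
For $d\in[d_*,1]$ set
$$\tau_d:=N^{-1+\epsilon}/d,\qquad \omega_\zeta:=(1-|\zeta|^2)^{1/2},\qquad \mathcal A_d:=\{\zeta: d/2\le1-|\zeta|^2\le4d\}.$$

**Proposition 3.1.** *Uniformly in $d\in[d_*,1]$, at $\tau=\tau_d$ we have*
$$\Big\|\int_{\mathcal A_d}\tau H_\zeta(\tau\omega_\zeta)\,\mathrm d^2\zeta\Big\|\prec1 .$$

**Proposition 3.2.** *Let $\tau=\tau_d$. W.v.h.p., for all $\zeta_0\in\mathcal A_d$ and $\eta=\tau\omega_{\zeta_0}$,*
$$H_{\zeta_0}(\eta)\lesssim N\int_{|\zeta-\zeta_0|\le N^{-1/2}}H_\zeta(\eta)\,\mathrm d^2\zeta .$$

The next result is needed only for Theorem 2.3. It says that the small singular vectors move on the scale $N^{-1/2}$, neither faster nor slower.

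**Proposition 3.3.** *Let $t=1$ and $d:=1-|z|^2\gtrsim N^{-1/2+2\epsilon}$. Let $\lambda_1\le\lambda_2\le\dots$ be the singular values of $Y=X-z$. There is a deterministic $\eta\asymp N^{-1+\epsilon}d^{-1/2}$ such that w.v.h.p.:*

*(i) $\lambda_4\lesssim\eta$ and $\operatorname{Tr}H\asymp N^\epsilon\eta^{-2}$;*

*(ii) $\min_{c\in\mathbf C}\|\widetilde H^{1/2}(1-cY)H^{1/2}\|_2^2\gtrsim N\eta^{-2}$;*

*(iii) $\eta^2\|H_w-H_z\|\lesssim\sqrt N|w-z|$ for $|w-z|\le cN^{-1/2}$, where $c>0$ is a constant.*

### 3.1. Proof of Theorem 2.2

By Proposition 4.2 below, we may assume that $1-|\sigma|^2\ge-d_*/10$ for each eigenvalue $\sigma$. Assign to $\sigma$ the scale $d=d_*$ if $1-|\sigma|^2<d_*$. Otherwise assign the scale $d=2^kd_*$ with $d\le1-|\sigma|^2<2d$.

Take $\tau=\tau_d$ and $\zeta_0:=\sqrt t\,\sigma$. Since $\tau_d\le d$, with equality for $d=d_*$, we have $0.8d\le1-|\zeta_0|^2\le3d$. Hence the disk $\mathcal B_\sigma$ of radius $N^{-1/2}$ around $\zeta_0$ lies in $\mathcal A_d$, and $\omega_\zeta\asymp\omega_{\zeta_0}$ on it.

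The eigenvector $\mathbf r$ lies in the kernel of $Y_{\zeta_0}$. With $\eta=\tau\omega_{\zeta_0}$ we have $N\eta^2/\tau\asymp N^\epsilon$, so Proposition 3.2 gives
$$\mathbf r\mathbf r^*\le\eta^2H_{\zeta_0}(\eta)\lesssim N^\epsilon\int_{\mathcal B_\sigma}\tau H_\zeta(\tau\omega_\zeta)\,\mathrm d^2\zeta.\tag{3.1}$$
For each $d$, every $\zeta$ belongs to $O_\prec(1)$ of the disks $\mathcal B_\sigma$, by Proposition 4.2. There are $O(\log N)$ scales. Summing (3.1) and using Proposition 3.1, we get $\|VV^*\|\prec N^\epsilon$. As $\epsilon$ is arbitrary, $\|V\|\prec1$.

Applied to $X^*$, this gives $\|L\|\prec1$ for the matrix $L$ of unit left eigenvectors. For simple spectrum we have $V^{-1}=\operatorname{diag}(1/\mathbf l_i^*\mathbf r_i)L^*$, and (2.1) follows. $\square$

The first inequality in (3.1), together with (4.5) below, also recovers the known delocalization bound
$$\max_i\big(\|\mathbf r_i\|_\infty+\|\mathbf l_i\|_\infty\big)\prec N^{-1/2}.\tag{3.2}$$

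### Outline of the paper

Section 4 collects the inputs. Proposition 3.1 is proved in Section 5, and Propositions 3.2 and 3.3 in Section 6. Sections 7 and 8 contain the upper and the lower bound of Theorem 2.3.

## 4. Local laws: set-up and results

### 4.1. Known results

Let $\rho=\rho(\zeta,\eta)$ be the positive solution of
$$\rho\big((\eta+t\rho)^2+|\zeta|^2\big)=\eta+t\rho.\tag{4.1}$$
It is the imaginary part of a Stieltjes transform at $\mathrm i\eta$. In particular $\eta\rho$ increases and $\rho/\eta$ decreases with $\eta$.

**Proposition 4.1** ([1, 2] and [11, Section 3], rescaled by $\sqrt t$). *There is a constant $c_0>0$ with the following property. Let $0\le\tau\le c_0$, and call $(\zeta,\eta)$ admissible if $|\zeta|\le1$, $\eta\le c_0$ and $N\eta\rho\gtrsim N^\epsilon$. Uniformly in admissible parameters,*
$$|\eta\langle H\rangle-\rho|\prec\frac1{N\eta},\qquad |\eta H_{jj}-\rho|+|\eta\widetilde H_{ii}-\rho|\prec\sqrt{\frac\rho{N\eta}},\qquad |(YH)_{ij}|\prec\delta_{ij}+\sqrt{\frac\rho{N\eta}},$$
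$$\eta\eta'\big\langle H_\zeta(\eta)H_{\zeta'}(\eta')+\widetilde H_\zeta(\eta)\widetilde H_{\zeta'}(\eta')\big\rangle\prec\frac{\rho\rho'}{|\zeta-\zeta'|^2}.\tag{4.2}$$

The left side of (4.2) is $N^{-1}\operatorname{Tr}(\operatorname{Im}G\operatorname{Im}G')$. Thus (4.2) is the decorrelation bound of [11], which holds up to the edge; see [10] for refinements in the bulk. By a net argument, all these bounds hold simultaneously in the parameters.

**Proposition 4.2** ([2, Section 2]). *W.v.h.p. $\max_i|\sigma_i|\le1+N^{-1/2+\xi}$, and every disk of radius $r\ge N^{-1/2}$ contains at most $N^{1+\xi}r^2$ eigenvalues.*

We also use the standard fact that $\|X\|\lesssim1$ w.v.h.p.

### 4.2. Consequences

If $1-|\zeta|^2\le4d$, then (4.1) gives $t^2\rho^3\le\eta+4d\rho$. Therefore
$$\rho\lesssim\sqrt d+\eta^{1/3},\qquad\rho^2\lesssim d+\sqrt{\rho\eta}.\tag{4.3}$$

We work along the characteristics $\eta=\tau\omega$, with $\omega$ and $\zeta$ fixed. Write $\rho=\omega(1+f)$ and $\Delta:=|\zeta|^2-1+\omega^2$. Then (4.1) becomes
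$$-\Delta=f\Big[\frac{\tau}{1+f}+t\omega^2(2+tf)\Big],$$
and the right side increases in $f>-1$. Hence
$$|f|\asymp\frac{|\Delta|}{\tau+\omega^2}\qquad\text{if }\Delta=o(\omega^2).\tag{4.4}$$
In this regime, if $\ell:=N\tau\omega^2\gtrsim N^\epsilon$, Proposition 4.1 gives
$$\tau\langle H\rangle=1+f+O_\prec(1/\ell),\qquad H_{jj}+\widetilde H_{ii}\prec1/\tau,\qquad|(YH)_{ij}|\prec\delta_{ij}+\omega.\tag{4.5}$$

**Lemma 4.3.** *For admissible parameters with $1-|\zeta|^2\le4d$ and $1-|\zeta'|^2\le4d$,*
$$\big\langle H_\zeta^{1/2}H_{\zeta'}^{1/2}+\widetilde H_\zeta^{1/2}\widetilde H_{\zeta'}^{1/2}\big\rangle\prec\frac d{|\zeta-\zeta'|^2}+\frac1{|\zeta-\zeta'|}.$$

*Proof.* We have $H(\eta)^{1/2}\lesssim1+\sum_k\eta_kH(\eta_k)$, where $\eta_k=2^k\eta$ runs over $[\eta,c_0]$. The terms containing the identity are $O_\prec(1)$. For the others, combine (4.2) with the trivial bound $\eta\eta'\langle HH'\rangle\prec\min(\rho/\eta',\rho'/\eta)$. This bounds each term by
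$$\frac{\rho\rho'}{|\zeta-\zeta'|^2+y},\qquad y:=\rho\eta+\rho'\eta'.$$
By (4.3), $\rho\rho'\lesssim d+\sqrt y$, and the claim follows. $\square$

### 4.3. Differentiation along the characteristics

Let $\nabla_{ij}$ be the gradient in the real coordinates of the entry $A_{ij}$ of a matrix $A$. Set $\mathcal L:=N^{-1}\sum_{ij}\partial_{ij}\bar\partial_{ij}$ in the complex case, and $\mathcal L:=(2N)^{-1}\sum_{ij}\partial_{ij}^2$ in the real case.

**Lemma 4.4.** *Let $F(t,A)$ be $C^1$ in $t$ and $C^3$ in $A$, with these derivatives bounded by $N^C(1+\|A\|)^C$. Then, at $A=\sqrt tX$,*
$$\frac{\mathrm d}{\mathrm dt}\mathbf EF=\mathbf E(\partial_t+\mathcal L)F+O\big(N^{-3/2+\xi}\,\mathbf E\mathcal R+N^{-D}\big),$$
*where $\mathcal R:=\sum_{ij}\sup_{|\theta|\le N^{-1/2+\xi}}|\nabla^3_{ij}F(t,A+\theta e_ie_j^*)|$.*

*Proof.* The derivative equals $\mathbf E\partial_tF+(2t)^{-1}\sum_{ij}\mathbf E[A_{ij}\cdot\nabla_{ij}F]$. Expand $\nabla_{ij}F$ to first order around $A_{ij}=0$, and use independence and the first two moments of $A_{ij}$. Then restore $A_{ij}$ in the Hessian. Since $|A_{ij}|\prec N^{-1/2}$, both steps cost at most the stated error. $\square$

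## 5. The integrated resolvent: Proof of Proposition 3.1

For $\tau\in[\tau_d,c_0]$ let
$$T:=1+\int_{\mathcal A_d}\tau H_\zeta(\tau\omega_\zeta)\,\mathrm d^2\zeta .$$
All integrals in this section are over $\mathcal A_d$, whose area is $O(d)$. Here $f=0$ and $\ell\gtrsim N^\epsilon$. We apply Lemma 4.4 to $F=\operatorname{Tr}T^p$, with an integer $p>8/\epsilon$.

### 5.1. Perturbing one entry

Replace $Y$ by $Y+\theta e_ie_j^*$. Let $H_k$ and $T_k$ be the parts of $H$ and $T$ of degree $k$ in $(\theta,\bar\theta)$. Set $\alpha:=HY^*e_i$, $\beta:=He_j$ and
$$\mathcal G:=\begin{pmatrix}\mathrm i\eta\widetilde H_{ii}&(YH)_{ij}\\(HY^*)_{ji}&\mathrm i\eta H_{jj}\end{pmatrix},\qquad\Theta:=\begin{pmatrix}0&\theta\\\bar\theta&0\end{pmatrix}.$$
The resolvent expansion of $G$ gives
$$H_k=\frac{(-1)^k}{\mathrm i\eta}\,(\alpha,\ \mathrm i\eta\beta)\,\Theta(\mathcal G\Theta)^{k-1}\begin{pmatrix}\alpha^*\\\mathrm i\eta\beta^*\end{pmatrix}.\tag{5.1}$$
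Define
$$B_{ij}:=\int\tau\alpha\beta^*,\qquad S_{ij}:=\int(\alpha\alpha^*+\eta^2\beta\beta^*).$$
Since $H(Y^*Y+\eta^2)H=H$, we have $\sum_{ij}S_{ij}=N(T-1)/\tau$ and $\sum_iS_{ii}=(T-1)/\tau$. Also $\|S_{ij}\|\le\int(\widetilde H_{ii}+H_{jj})\prec d/\tau$.

For $k=1$ we have $T_1=-\theta B_{ij}-\bar\theta B_{ij}^*$. The bounds $\alpha\alpha^*\le H$ and $\beta\beta^*\le H_{jj}H$ give
$$\pm T_1\le|\theta|\int\tau\big(\tau^{-1/2}\alpha\alpha^*+\tau^{1/2}\beta\beta^*\big)\prec|\theta|\tau^{-1/2}T .$$
By (4.5), $\|\mathcal G\|\prec\omega+\delta_{ij}$. So w.v.h.p., for all $k\ge2$,
$$\pm T_k\le(N^\xi|\theta|)^k\,(1+d^{-1/2}\delta_{ij})\,S_{ij}.\tag{5.2}$$
Note that $\pm A\le S$ implies $A^2\le\|S\|S$. With $\vartheta:=N^\xi\tau^{-1/2}|\theta|$, we conclude that for all $k\ge1$
$$\|T_k\|\le\vartheta^k\|T\|,\qquad T_k^2\le\vartheta^{2k}M_{ij},\qquad M_{ij}:=\tau\big(S_{ij}+B_{ij}B_{ij}^*+B_{ij}^*B_{ij}\big).\tag{5.3}$$

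### 5.2. The quadratic variation

The decorrelation in $\zeta$ enters through the following bound.

**Lemma 5.1.** $\sum_{ij}M_{ij}\prec NT$.

*Proof.* For any vector $x$,
$$\frac1N\sum_{ij}|B_{ij}^*x|^2=\iint K_1(\zeta,\zeta')\,(Y_\zeta H_\zeta x)^*(Y_{\zeta'}H_{\zeta'}x),\qquad K_1:=\tau^2\langle H_\zeta H_{\zeta'}\rangle,$$
$$\frac1N\sum_{ij}|B_{ij}x|^2=\iint K_2(\zeta,\zeta')\,(\tau H_\zeta x)^*(\tau H_{\zeta'}x),\qquad K_2:=\langle Y_\zeta H_\zeta H_{\zeta'}Y_{\zeta'}^*\rangle.$$
Both kernels are bounded by $N^C$. By (4.2), $K_1\prec|\zeta-\zeta'|^{-2}$. By the singular value decomposition and Cauchy–Schwarz, $|K_2|$ is at most the quantity in Lemma 4.3.

A disk of radius $r$ meets $\mathcal A_d$ in a set of area $O(\min(r^2,dr))$. Hence
$$\sup_\zeta\int K_1\,\mathrm d^2\zeta'\prec1,\qquad\sup_\zeta\int|K_2|\,\mathrm d^2\zeta'\prec d.$$
On the other hand, $|YHx|^2\le x^*Hx$ and $|\tau Hx|^2\lesssim d^{-1}x^*Hx$. By the Schur test, both double integrals are $O_\prec(\tau^{-1}x^*Tx)$, simultaneously in $x$. $\square$

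### 5.3. The drift

Sum (5.1) with $k=2$ over $i$ and $j$. This gives $\mathcal LH=\langle H\rangle(H-2\eta^2H^2)$ in the complex case. In the real case there is the additional term $N^{-1}HY^*(HY^*)^{\mathsf t}H$, together with its adjoint. Their sum lies between $\pm2(N\eta^2)^{-1}H$, and $N\eta^2=\tau\ell$.

Since $\partial_t(\tau H)=-(H-2\eta^2H^2)$, the main terms combine to $(\tau\langle H\rangle-1)(H-2\eta^2H^2)$. By (4.5),
$$(\partial_t+\mathcal L)T\prec N^{-\epsilon}\tau^{-1}T.\tag{5.4}$$

### 5.4. Conclusion

Let $A_1,\dots,A_m$ be Hermitian, $m\ge2$, and let $n_1,\dots,n_m\ge0$ have sum $n$. Then
$$|\operatorname{Tr}T^{n_1}A_1\cdots T^{n_m}A_m|\le\max_k\big(\operatorname{Tr}T^nA_{k-1}^2\big)^{1/2}\big(\operatorname{Tr}T^nA_k^2\big)^{1/2}\prod_{l\ne k-1,k}\|A_l\|,\tag{5.5}$$
with cyclic indices. Indeed, the three lines theorem reduces this to complex exponents of which one has real part $n$ and the others are imaginary. In that case it is Cauchy–Schwarz.

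The part of $F$ of degree $k$ is $p\operatorname{Tr}(T^{p-1}T_k)+F_k'$. Here $F_k'$ is a sum of at most $2^{p+k}$ traces, each containing $m$ factors $T_{k_l}$ with $2\le m\le k$. Hölder's inequality gives
$$\|T\|^{m-2}\operatorname{Tr}T^{p-m+1}\le N^{\frac{m-2}{p-1}}\operatorname{Tr}T^{p-1}.$$
By (5.2), (5.3), (5.5) and Lemma 5.1, w.v.h.p. for all $k\ge2$,
$$\sum_{ij}\sup_{|\theta|=1}|F_k'|\lesssim(N^\xi\tau^{-1/2})^kN^{1+\frac{k-2}{p-1}}\operatorname{Tr}T^{p-1},\qquad\sum_{ij}\sup_{|\theta|=1}|\operatorname{Tr}T^{p-1}T_k|\lesssim N^{k\xi}\frac N\tau\operatorname{Tr}T^p.\tag{5.6}$$
The coefficients of a homogeneous polynomial in $\theta,\bar\theta$ are bounded by its supremum on the unit circle. We may therefore differentiate termwise. For $|\theta|\le N^{-1/2+\xi}$ the series converge geometrically, because $N\tau\ge N^\epsilon$ and $p>8/\epsilon$. Thus
$$N^{-3/2}\mathcal R\prec\tau^{-1}\big(N^{-1/2}\operatorname{Tr}T^p+\operatorname{Tr}T^{p-1}\big).$$
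By (5.4) and the case $k=2$ of (5.6),
$$(\partial_t+\mathcal L)F\prec\tau^{-1}\big(N^{-\epsilon}\operatorname{Tr}T^p+\operatorname{Tr}T^{p-1}\big).$$

Set $y(\tau):=(\mathbf E\langle T^p\rangle)^{1/p}\ge1$. Since $T\le N^C$, the exceptional events are negligible, and Lemma 4.4 gives
$$-y'(\tau)\lesssim N^\xi\tau^{-1}(N^{-\epsilon}y+1).$$
The bound $H\le\eta^{-2}$ shows that $y(c_0)\lesssim1$. By Gronwall's inequality, $y(\tau_d)\lesssim N^\xi$. As $p$ is arbitrarily large and $\|T\|^p\le N\langle T^p\rangle$, we get $\|T\|\prec1$. $\square$

## 6. The log-determinant on small disks

Fix $\zeta_0$ with $\omega^2:=1-|\zeta_0|^2\gtrsim d_*$. In this section $\eta=\tau\omega$ is the same for all $\zeta$, and the subscript $0$ refers to $\zeta_0$. For $s\le N^{-1/2}$, let $\operatorname{av}$ be the average over the circle $|\zeta-\zeta_0|=s$, and set
$$\varphi_\zeta:=\log\det(Y_\zeta^*Y_\zeta+\eta^2),\qquad U(s):=\operatorname{av}\varphi_\zeta-\varphi_0.$$
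We have $\partial_\zeta\bar\partial_\zeta\varphi=\eta^2\operatorname{Tr}H\widetilde H\ge0$, so $U$ is non-negative and increasing in $s$.

Upper bounds on the overlaps of left and right singular vectors, which make up $\operatorname{Tr}H\widetilde H$, were proved in [9, 18]. We need a two-sided estimate up to the edge, and prove it directly.

**Lemma 6.1.** *There are constants $c,C>0$ such that, if $N\tau\omega^2\asymp N^\epsilon$, then w.v.h.p.*
$$cNs^2-N^{-\epsilon/4}\le U(s)\le CNs^2+N^{-\epsilon/4}.$$

### 6.1. Proof of Lemma 6.1

We let $\tau$ decrease from $c_0$ to its final value.

**Step 1: $U$ bounds its own gradient.** The columns of
$$E_\zeta:=\begin{pmatrix}Y_\zeta\\\eta\end{pmatrix}H_\zeta^{1/2}$$
are orthonormal. The projection $P_\zeta:=E_\zeta E_\zeta^*$ has blocks $1-\eta^2\widetilde H$, $\eta YH$, $\eta HY^*$ and $\eta^2H$. Hence $\|P_\zeta-P_0\|_2=\eta\|G_\zeta-G_0\|_2$.

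The singular values of $E_0^*E_\zeta$ are the cosines of the principal angles between the two ranges. Since $\sin^2\le-\log\cos^2$,
$$\tfrac12\|P_\zeta-P_0\|_2^2\le-\log|\det E_0^*E_\zeta|^2=\varphi_\zeta+\varphi_0-\log|\det(Y_0^*Y_\zeta+\eta^2)|^2.$$
The right side is Calabi's diastasis [6]. The last logarithm is subharmonic in $\zeta$, so its average is at least $2\varphi_0$. Therefore
$$\mathfrak d^2:=\operatorname{av}\|G_\zeta-G_0\|_2^2\le\frac{2U}{\eta^2}=\frac{2NU}{\tau\ell}.\tag{6.1}$$

**Step 2: derivatives.** Adding $\theta e_ie_j^*$ to $Y_\zeta$ changes $\varphi_\zeta$ by
$$\log\det(1+\mathcal G\Theta)=\log\big(|1+\theta g_\zeta|^2+|\theta|^2h_\zeta\big),\qquad g_\zeta:=(HY^*)_{ji},\quad h_\zeta:=\eta^2\widetilde H_{ii}H_{jj}.\tag{6.2}$$
Both $g_\zeta$ and $h_\zeta$ are $O_\prec(1)$. For $|\theta|\le N^{-1/2+\xi}$, the first three $\theta$-derivatives of (6.2) are Lipschitz in $g$ with constant $O_\prec(1)$. Their Lipschitz constants in $h$ are $O_\prec(N^{-1/2})$, $O_\prec(1)$ and $O_\prec(|g|+N^{-1/2})$, respectively.

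The difference $|h_\zeta-h_0|$ is bounded, up to $N^\xi$, by two diagonal entries of $G_\zeta-G_0$ in absolute value. Moreover $\sum_j|g|^2\le\widetilde H_{ii}$ and $\sum_i|g|^2\le H_{jj}$, and both are $O_\prec(1/\tau)$. Take suprema over $\theta$ inside the sums. Cauchy–Schwarz then gives $|\nabla_{ij}U|\prec1$ and
$$\sum_{ij}|\nabla_{ij}U|^2\prec\mathfrak d^2,\qquad\sum_{ij}|\nabla_{ij}^2U|^2\prec N\mathfrak d^2,\qquad\sum_{ij}|\nabla^3_{ij}U|\prec N\tau^{-1/2}\mathfrak d.\tag{6.3}$$

**Step 3: drift.** By (6.2), in the complex case
$$(\partial_t+\mathcal L)\varphi_\zeta=N\omega^2\big[(\tau\langle H_\zeta\rangle-1)^2-1\big].$$
In the real case there is the additional term $-N^{-1}\operatorname{Re}\sum_{ij}g_\zeta^2$. Its contribution to the drift of $U$ is $O_\prec((N\tau)^{-1/2}\mathfrak d)$.

By (4.4), $f_0=0$ and $|f_\zeta|\lesssim N^{-\epsilon/2}$. So (4.5) and (6.1) give
$$(\partial_t+\mathcal L)U=N\omega^2\operatorname{av}f_\zeta^2+O_\prec\big(\tau^{-1}N^{-\epsilon/2}(1+U)\big).\tag{6.4}$$
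Let $\mathfrak u(\tau):=\int_\tau^{c_0}N\omega^2\operatorname{av}f_\zeta^2\,\mathrm d\tau'$. We have $\operatorname{av}\Delta^2=2|\zeta_0|^2s^2+s^4$, so (4.4) gives $\mathfrak u\lesssim Ns^2$. The final $\tau$ is $o(1)$ and satisfies $\tau\lesssim\omega^2$. Hence at the final time also $\mathfrak u\gtrsim Ns^2|\zeta_0|^2$.

**Step 4: conclusion.** At $\tau=c_0$ we have, w.v.h.p.,
$$N\omega^2\lesssim\eta^2\operatorname{Tr}H\widetilde H\le\operatorname{Tr}H\lesssim N$$
on the whole disk. Thus initially $U\in I:=[c'Ns^2\omega^2,C'Ns^2]$ for suitable constants.

Let $\Lambda:=\operatorname{dist}(U-\mathfrak u,I)$, so that $U\lesssim1+\Lambda$. Apply Lemma 4.4 to $\Lambda^p$ with $p\ge4$. By (6.1) and (6.3), each of the sums
$$\frac1N\sum|\nabla U|^2,\qquad N^{-3/2}\sum|\nabla U||\nabla^2U|,\qquad N^{-1}\sum|\nabla U|^3$$
is $O_\prec(\tau^{-1}N^{-\epsilon}U)$. Furthermore $N^{-3/2}\sum|\nabla^3U|\prec\tau^{-1}N^{-\epsilon/2}\sqrt U$. The shift by $\theta$ changes $\Lambda$ by $O_\prec(N^{-1/2})$.

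Together with (6.4), this shows that $y:=(\mathbf E\Lambda^p+N^{-p\epsilon/2})^{1/p}$ satisfies
$$-y'\lesssim N^{\xi-\epsilon/2}\tau^{-1}(1+y),\qquad y(c_0)\lesssim N^{-\epsilon/2}.$$
Hence $\Lambda\prec N^{-\epsilon/2}$. The lemma follows from the bounds on $\mathfrak u$ and from $\omega^2+|\zeta_0|^2=1$. $\square$

### 6.2. Proof of Proposition 3.2

By Lemma 6.1 and a net argument, $U(s)\lesssim1$ for all $s\le N^{-1/2}$ and all $\zeta_0\in\mathcal A_d$.

Let $x$ be a unit vector. By Cramer's rule, $e^{\varphi_\zeta}x^*H_\zeta x$ is the determinant of $Y_\zeta^*Y_\zeta+\eta^2$ compressed to $x^\perp$. By Cauchy–Binet, it is a sum of squared moduli of holomorphic functions of $\zeta$. Its logarithm is therefore subharmonic, and
$$x^*H_0x\le e^{U(s)}\exp\big(\operatorname{av}\log x^*H_\zeta x\big)\lesssim\operatorname{av}x^*H_\zeta x.$$
Integrating over the radius $s$ proves the claim. $\square$

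### 6.3. Proof of Proposition 3.3

Take $\tau=\tau_d$ and $\zeta_0=\sqrt t\,z$, so that $\omega^2\asymp d$ and $\ell\asymp N^\epsilon$. We prove the statements for $Y=Y_0=\sqrt t(X-z)$ and $\eta=\tau\omega$. Dividing by $\sqrt t$ then gives the proposition.

*(i)* By (4.5), $\sum_j\eta^2/(\lambda_j^2+\eta^2)=\ell(1+o(1))$. Let $K$ be a large constant. Use Proposition 4.1 and (4.3), noting that $\eta\lesssim\omega^3$.

- The terms with $\lambda_j<\eta/K$ contribute at most $2(\eta/K)^2\operatorname{Tr}H(\eta/K)\lesssim\ell/K$.
- The terms with $\lambda_j>K\eta$ contribute at most $2\eta^2\operatorname{Tr}H(K\eta)\lesssim K^{-2/3}\ell$.

So at least $\ell/2$ singular values lie in $[\eta/K,K\eta]$. This proves (i).

*(iii)* Write $H=H_0$ and $u=\zeta-\zeta_0$. Define
$$E^\perp:=\begin{pmatrix}\eta\\-Y^*\end{pmatrix}\widetilde H^{1/2},\quad J:=H^{1/2}Y^*H^{1/2},\quad B_0:=\eta\widetilde H^{1/2}H^{1/2},\quad B_1:=\eta\widetilde H^{1/2}YH^{1/2}.$$
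The matrix $(E_0,E^\perp)$ is unitary. With $Z(u):=uB_0(1-uJ)^{-1}$ we have
$$\begin{pmatrix}Y_\zeta\\\eta\end{pmatrix}H^{1/2}=(E_0-E^\perp Z)(1-uJ),$$
and therefore
$$\varphi_\zeta-\varphi_0=\log|\det(1-uJ)|^2+\log\det(1+Z^*Z).$$

Choose $s_1=c_1N^{-1/2}$ with $U(s_1)\le1/10$. By Jensen's formula, the first term has average $2\sum_\nu\log_+(s|\nu|)$, where $\nu$ runs over the eigenvalues of $J$. Hence $1-uJ$ is invertible for $|u|\le s_1/2$.

On this disk the second term is subharmonic and non-negative, and its circle averages equal $U$. By the Poisson formula it is at most $3/10$ for $|u|\le s_1/4$. There $\|Z\|_2\le1$, and the Schwarz lemma gives $\|Z(u)\|_2\le4|u|/s_1$.

As $P_\zeta$ projects onto the range of $E_0-E^\perp Z$,
$$P_\zeta-P_0=-E^\perp ZE_0^*-E_0Z^*(E^\perp)^*+O(\|Z\|_2^2),\tag{6.5}$$
with the error in trace norm. The lower right block of (6.5) gives (iii).

*(ii)* By Parseval's identity, for $s\le s_1/4$,
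$$U(s)\le\operatorname{av}\|Z\|_2^2\le s^2\|B_0\|_2^2+(4s/s_1)^4.$$
Take $s$ to be a small constant multiple of $s_1$. The lower bound of Lemma 6.1 then yields $\|B_0\|_2^2\gtrsim N$.

The trace of the lower right block of (6.5) reads
$$\eta^2\operatorname{Tr}(H_\zeta-H_0)=2\operatorname{Re}\operatorname{Tr}B_1^*Z(u)+O(1).$$
The left side equals $\ell f_\zeta+O_\prec(1)$. This is $O_\prec(1)$, since $d\gtrsim N^{-1/2+2\epsilon}$. The first Fourier coefficient on the circle $|u|=s_1/4$ therefore gives $|\operatorname{Tr}B_1^*B_0|\prec\sqrt N$.

The singular values in $[\eta/K,K\eta]$ ensure that $\|B_1\|_2^2\gtrsim N^\epsilon$. Thus
$$\min_c\|B_0-cB_1\|_2^2=\|B_0\|_2^2-O_\prec(N^{1-\epsilon})\gtrsim N,$$
which is (ii). $\square$

## 7. Upper bound: Proof of Theorem 2.3(ii)

### 7.1. Removing a row

This subsection is used for both bounds. Let $N^{-1/2}\mathbf x$ be the first row of $X$. Let $N^{-1/2}\mathbf b$ be its first column without the top entry, and let $X'$ be the minor obtained by deleting both. Up to a factor $1+O(1/N)$, $X'$ is again an i.i.d. matrix, so all results above apply to it.

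From now on $Y=X'-z$, and $H,\widetilde H,\lambda_j,\eta$ are as in Proposition 3.3 for this matrix. Set
$$R:=Y^{-1},\qquad r(z):=(1,-N^{-1/2}R\mathbf b),\qquad g(z):=N^{-1/2}\,\mathbf x\cdot r(z)-z.$$
Then $(X-z)r(z)=g(z)e_1$ and $\det(X-z)=g(z)\det Y$. Hence a simple zero $\sigma$ of $g$ outside the spectrum of $X'$ is a simple eigenvalue of $X$.

Let $\mathbf l$ be its unit left eigenvector, with first coordinate $l_1$. Differentiating $(\sigma-z)\mathbf l^*r(z)=\bar l_1g(z)$ at $z=\sigma$ gives
$$\kappa(\sigma)=\frac{|r(\sigma)|}{|l_1|\,|g'(\sigma)|}.\tag{7.1}$$
The vector $r$ is independent of $\mathbf x$, and
$$|r\wedge r'|\ge|Q|/N,\qquad Q:=R\mathbf b\wedge R^2\mathbf b.\tag{7.2}$$

### 7.2. Small ball estimates

The following is the complex form of a bound from [20]. The proof follows [17].

**Lemma 7.1.** *If a vector in $\mathbf C^n$ has i.i.d. coordinates with density $\nu\le M$, then its projection to any $k$-dimensional complex subspace has density at most $(eM)^k$.*

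*Proof.* Let $\mathcal F$ be the orthogonal complement of the subspace, and $c_j:=|P_{\mathcal F}e_j|^2$. Then $\sum_j(1-c_j)=k$. The density in question is an integral of $\prod_j\nu$ over a translate of $\mathcal F$. The geometric Brascamp–Lieb inequality [4] bounds it by
$$\prod_j\Big(c_j^{-1}\int\nu^{1/c_j}\Big)^{c_j}\le\prod_j(eM)^{1-c_j}.\qquad\square$$

**Lemma 7.2.** *Let $Y$ be a deterministic invertible matrix satisfying (i) and (ii) of Proposition 3.3. Let the coordinates of $\mathbf b$ satisfy Assumption 2.1 and have a bounded density on $\mathbf C$. Then for $u\ge N^{-2}$,*
$$\mathbf P\Big(|Q|\le\frac{u\sqrt N}{\lambda_1\eta}\Big)\lesssim N^\xi u^2.$$

*Proof.* Write $Y=\sum_j\lambda_j\mathbf u_j\mathbf v_j^*$. Set
$$\beta_j:=\mathbf u_j^*\mathbf b,\qquad W_{ij}:=\mathbf u_i^*R\mathbf u_j,\qquad\mu_i:=(\lambda_i^2+\eta^2)^{-1/2}.$$
Then
$$|Q|^2=\sum_{k<i}\frac{|q_{ki}|^2}{\lambda_k^2\lambda_i^2},\qquad q_{ki}:=\beta_k(W\beta)_i-\beta_i(W\beta)_k,\tag{7.3}$$
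and hypothesis (ii) reads
$$\sum_{ij}\mu_i^2(\mu_j\lambda_j)^2|W_{ij}-c\delta_{ij}|^2\gtrsim N\eta^{-2}\qquad\text{for all }c\in\mathbf C.\tag{7.4}$$

*A scalar estimate.* Fix $k$ and a vector $y$ with $y_k=0$, and let $q:=\sum_iy_iq_{ki}$. Let $p$ be a unit vector with $p_k=0$ and $y\cdot p=0$. Writing $\beta=ap+\beta'$ with $\beta'\perp p$, we find
$$q(\beta)=a\big[\beta'_k\,(y\cdot Wp)-(y\cdot\beta')(Wp)_k\big]+q(\beta').$$
The bracket is a linear form in $\beta'$ of norm
$$L:=\big(|y\cdot Wp|^2+|y|^2|(Wp)_k|^2\big)^{1/2}.$$
Only the projection of $\beta$ to a subspace of dimension at most five is involved. This projection has a bounded density by Lemma 7.1, and its norm is $O_\prec(1)$. Integrating first in $a$ and then in $\beta'$, we get
$$\mathbf P(|q|\le uL)\lesssim N^\xi u^2.\tag{7.5}$$

*Case 1: $\sum_{j\ge2}|W_{1j}|^2\ge c_*N$*, for a small constant $c_*$. Choose $m\in\{2,3\}$ so that at least half of this sum comes from $j\ne m$. Take $k=1$, $y=e_m$, and $p$ proportional to $(\overline{W_{1j}})_{j\ne1,m}$. Then $L\gtrsim\sqrt N$. By (7.3), $|q|\le\lambda_1\lambda_m|Q|\lesssim\lambda_1\eta|Q|$. So (7.5) gives the claim.

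*Case 2: otherwise.* Now (7.4) remains true without the entries $(1,j)$, $j\ge2$. For $k\le3$ let
$$D_k^2:=\min_c\sum_{i,j\ne k}\mu_i^2|W_{ij}-c\delta_{ij}|^2,$$
with minimizer $c_k$. The entry $(4,4)$ shows that $|c_k-c_1|\lesssim\eta(D_k+D_1)$.

Use (7.4) with $c=c_1$. The entries with $i,j\ne1$ contribute at most $D_1^2$. Each entry of the first column occurs in $D_2$ or $D_3$, and carries the weight $(\mu_1\lambda_1)^2\le\lambda_1^2/\eta^2$. Hence
$$N\eta^{-2}\lesssim D_1^2+(\lambda_1/\eta)^2(D_2^2+D_3^2).$$
Since $\lambda_3\lesssim\eta$, there is a $k\le3$ with
$$D_k/\lambda_k\gtrsim\sqrt N/(\lambda_1\eta).\tag{7.6}$$

Let $W'$ be $W$ without row and column $k$. Set $M:=\operatorname{diag}(\mu_i)_{i\ne k}$ and $A:=(W'-c_k)^{\mathsf t}M$. Then $\|A\|_2=D_k$ and $\operatorname{Tr}MA=0$.

Take $y=M\mathbf g$, where $\mathbf g$ is an independent standard complex Gaussian vector. The best choice of $p$ gives $L\ge|A\mathbf g\wedge M\mathbf g|/|M\mathbf g|$. By Wick's formula and hypothesis (i),
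$$\mathbf E|A\mathbf g\wedge M\mathbf g|^2=D_k^2\|M\|_2^2+\|AM\|_2^2-\|MA\|_2^2\ge\tfrac12D_k^2\|M\|_2^2.$$
Hypercontractivity, the Paley–Zygmund inequality and Markov's inequality for $|M\mathbf g|^2$ now show that $L\gtrsim D_k$ on an event $\Omega$. This event depends only on $\mathbf g$, and $\mathbf P(\Omega)\gtrsim1$.

For fixed $\beta$, the variable $q$ is Gaussian with variance at most $\lambda_k^2|Q|^2$, by (7.3). So for a large constant $C$, the event $\Omega\cap\{|q|\le C\lambda_k|Q|\}$ has $\mathbf g$-probability at least $\mathbf P(\Omega)/2$. By Fubini's theorem,
$$\mathbf P(|Q|\le v)\lesssim\mathbf E_{\mathbf g}\big[\mathbf 1_\Omega\,\mathbf P_{\mathbf b}(|q|\le C\lambda_kv)\big].$$
The claim follows from (7.5) and (7.6). $\square$

### 7.3. Counting ill-conditioned eigenvalues

Since $\chi$ has a density, almost surely the spectrum of $X$ is simple and disjoint from that of $X'$. Put $\delta:=\sqrt2N^{-1/4-\gamma}$. Let $\mathcal N$ be the number of zeros of $g$ in $|z|<1+N^{-1/2+\epsilon}$ at which $|g'|<\delta|r|$.

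By (3.2), each left eigenvector has at least $N^{1-\xi}$ coordinates of modulus at least $(2N)^{-1/2}$. We may use any index in place of $1$ in (7.1). Averaging over this index, as in the distance method of [19], gives
$$\mathbf P\big(\max_i\kappa(\sigma_i)>N^{3/4+\gamma}\big)\lesssim N^\xi\,\mathbf E\mathcal N+N^{-D}.\tag{7.7}$$

The area formula gives the Kac–Rice bound
$$\mathcal N\le\liminf_{a\to0}\frac1{\pi a^2}\int|g'|^2\,\mathbf 1\big(|g|<a,\ |g'|<\delta|r|\big)\,\mathrm d^2z .$$
Condition on $X'$ and $\mathbf b$. By Lemma 7.1, $g(z)$ has density $O(N/|r|^2)$, and the pair $(g(z),g'(z))$ has density $O(N^2/|r\wedge r'|^2)$. By Fatou's lemma,
$$\mathbf E\mathcal N\lesssim N\delta^2\int\mathbf E\min\Big(1,\frac{N\delta^2|r|^4}{|r\wedge r'|^2}\Big)\,\mathrm d^2z.\tag{7.8}$$

The region where $d:=1-|z|^2<N^{-1/2+2\epsilon}$ contributes $O(N^{1/2+2\epsilon}\delta^2)$. Elsewhere Proposition 3.3 applies. It gives $\|R\|_2^2\lesssim(\eta/\lambda_1)^2\operatorname{Tr}H\lesssim N^\epsilon\lambda_1^{-2}$, and so $|r|^2\prec N^{\epsilon-1}\lambda_1^{-2}$. By (7.2) and Lemma 7.2, the integrand in (7.8) is at most
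$$N^{2\epsilon+\xi}\,\mathbf E\min(1,\delta^2\eta^2/\lambda_1^2)+N^{-D}.$$

Let $\mathrm{dist}_k$ be the distance from the $k$-th row of $Y$ to the span of the other rows. Then $\lambda_1^{-2}\le\sum_k\mathrm{dist}_k^{-2}$, and $\mathbf P(\mathrm{dist}_k\le y)\lesssim Ny^2$ by Lemma 7.1. The last expectation is therefore
$$O(N^2\delta^2\eta^2\log N)=O(N^{2\epsilon+\xi}\delta^2/d).$$
Integrating in $z$, we find
$$\mathbf E\mathcal N\lesssim N^{1/2+2\epsilon}\delta^2+N^{1+5\epsilon}\delta^4\lesssim N^{5\epsilon-2\gamma}.$$
Take $\epsilon$ much smaller than $\gamma$, and decrease $\gamma$ slightly to absorb the factor $N^\xi$ in (2.1). Then (7.7) and (2.1) prove Theorem 2.3(ii). $\square$

## 8. Lower bound: Proof of Theorem 2.3(i)

No density is assumed in this section. We take $\epsilon$ much smaller than $\gamma$, and the constants in $O(\epsilon)$ are absolute.

Let $\mathcal Z$ be the set of points of the lattice $N^{-3/4}(\mathbf Z+\mathrm i\mathbf Z)$ in the disk $|z-2\mathrm iN^{-\gamma}|\le N^{-\gamma}$. Then $\#\mathcal Z\asymp N^{3/2-2\gamma}$, and $\eta\asymp N^{-1+\epsilon}$ on $\mathcal Z$. We look for a point of $\mathcal Z$ at which both $g$ and $g'$ are unusually small.

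### 8.1. Regular points

Call $z\in\mathcal Z$ *regular* if $\lambda_1(z)\ge N^{-1-3\epsilon}$. We claim that each $z$ is regular with probability $1-o(1)$.

By Propositions 3.3 and 4.1, the left singular vector $\mathbf u_1$ satisfies $|\mathbf u_1(k)|^2\lesssim\eta^2\widetilde H_{kk}\prec N^{-1+\epsilon}$. Since $\mathrm{dist}_k\le\lambda_1/|\mathbf u_1(k)|$, averaging over $k$ as in (7.7) gives
$$\mathbf P(\lambda_1\le y)\lesssim N^{\epsilon+\xi}\,\mathbf P(\mathrm{dist}_1\le\sqrt{2N}y)+N^{-D}.$$
Let $\mathbf n$ be a unit vector annihilated by the other rows of $Y$, and depending only on them. The Sherman–Morrison formula for deleting the first row gives
$$|\mathbf n(k)|^2\le\eta^2H_{kk}+|(YH)_{1k}|^2/\widetilde H_{11}\prec N^{-1+\epsilon}.$$
By the Berry–Esseen theorem, $\mathbf P(\mathrm{dist}_1\le\sqrt{2N}y)\lesssim Ny+N^{-1/2+\epsilon}$. This proves the claim.

Let $z$ be regular. We have $\|\eta^2H\|=\eta^2/(\lambda_1^2+\eta^2)$. So Proposition 3.3(iii) shows that $\lambda_1(w)\gtrsim N^{-1-3\epsilon}$ on the disk $\mathcal B_z:=\{|w-z|\le N^{-1/2-9\epsilon}\}$. On this disk,
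$$RR^*\lesssim N^{8\epsilon}H,\qquad R^*R\lesssim N^{8\epsilon}\widetilde H.\tag{8.1}$$
Hence the rows and columns of $R$ have norm at most $N^{1/2+O(\epsilon)}$. By Cauchy's formula, the columns of $R^2=R'$ at $z$ have norm at most $N^{1+O(\epsilon)}$.

Moment bounds for linear forms in $\mathbf b$ and $\mathbf x$, followed by Cauchy's formula, give w.v.h.p.
$$\|r\|_\infty\le N^{O(\epsilon)},\qquad\|r'\|_\infty\le N^{1/2+O(\epsilon)},\qquad|g''|\le N^{1+O(\epsilon)}\tag{8.2}$$
on the concentric disk of half the radius.

Call a regular point *good* if $|r\wedge r'|\ge N^{3/2-C\epsilon}$ there, for a large constant $C$. We claim that, conditionally on $X'$, this fails with probability $o(1)$. By (7.2), it suffices to show that $|Q|\ge N^{5/2-O(\epsilon)}$.

- For complex Gaussian $\mathbf b$, this follows from Lemma 7.2.
- For real Gaussian $\mathbf b$, the mean of $|Q|^2$ is at least as large as in the complex case. The Carbery–Wright inequality [7] states that $\mathbf P(|P|\le u\,\mathbf E|P|)\lesssim u^{1/4}$ for a Gaussian polynomial $P$ of degree four. We apply it to $P=|Q|^2$.
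- For general $\mathbf b$, we use Lindeberg's replacement on a smooth cutoff of $N^{-5+O(\epsilon)}|Q|^2$. Each coordinate of $\mathbf b$ moves the pair $(N^{-1}R\mathbf b,N^{-3/2}R^2\mathbf b)$ by $N^{-1/2+O(\epsilon)}$. The total error is therefore $N^{-1/2+O(\epsilon)}$.

By Markov's inequality, with probability $1-o(1)$ at least half of the points of $\mathcal Z$ are good.

### 8.2. Decorrelation

For a good point $z$, let $\mathbf e_0(z),\mathbf e_1(z)$ be the Gram–Schmidt orthonormalization of $r(z),r'(z)$. By (8.2) and the lower bound on $|r\wedge r'|$, we have $|r|=N^{1/2+O(\epsilon)}$ and $\|\mathbf e_a\|_\infty\le N^{-1/2+O(\epsilon)}$. Moreover,
$$\begin{pmatrix}g(z)\\N^{-1/2}g'(z)\end{pmatrix}=A_z\,\Xi_z-\begin{pmatrix}z\\N^{-1/2}\end{pmatrix},\qquad\Xi_z:=\begin{pmatrix}\mathbf x\cdot\mathbf e_0\\\mathbf x\cdot\mathbf e_1\end{pmatrix}.\tag{8.3}$$
Here $A_z$ is a triangular matrix independent of $\mathbf x$, with $\|A_z^{\pm1}\|\le N^{O(\epsilon)}$.

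Let $z_1,z_2$ be good points at distance $\varrho\ge N^{-1/2+\gamma/2}$. Take $w_a\in\mathcal B_{z_a}$ and write $R_a:=R(w_a)$. By (8.1), Lemma 4.3 and (4.2),
$$|\operatorname{Tr}R_1^*R_2|\prec N^{1+O(\epsilon)}\varrho^{-2},\qquad\|R_1^*R_2\|_2\prec N^{3/2+O(\epsilon)}\varrho^{-1}.$$
The moment bound for quadratic forms in $\mathbf b$ then gives $|r(w_1)^*r(w_2)|\le N^{1-\gamma/2+O(\epsilon)}$ w.v.h.p. Cauchy's formula in $\bar w_1$ and $w_2$ extends this to the derivatives. Consequently
$$|\mathbf e_a(z_1)^*\mathbf e_b(z_2)|\le N^{-\gamma/2+O(\epsilon)},\qquad a,b\in\{0,1\}.\tag{8.4}$$

In the real case we have $r(\bar z)=\overline{r(z)}$, and $|\bar z_1-z_2|\ge2N^{-\gamma}$ on $\mathcal Z$. So the same argument bounds $\mathbf e_a(z_1)\cdot\mathbf e_b(z_2)$ for all good $z_1,z_2$, including $z_1=z_2$.

### 8.3. The second moment

Condition on $X'$ and $\mathbf b$. We may assume that the conclusions above hold and that all very high probability events retain very high conditional probability.

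Fix non-zero smooth functions $\psi_0,\psi_1$ with values in $[0,1]$, supported in $\{|w|\le1\}$ and $\{1\le|w|\le2\}$ respectively. Set
$$\Phi_z:=\psi_0\big(N^{1/2-\gamma}g(z)\big)\,\psi_1\big(N^{-1/4-\gamma}g'(z)\big),\qquad\Sigma:=\sum_{z\text{ good}}\Phi_z.$$

Suppose that $\Phi_z>0$. By (8.2) and Rouché's theorem, $g$ has a simple zero $\sigma$ with $|\sigma-z|\le2N^{-3/4}$, and $|g'(\sigma)|\le3N^{1/4+\gamma}$. Also $|r(\sigma)|\ge N^{1/2-O(\epsilon)}$. So (7.1) and (3.2) give
$$\kappa_V\ge\kappa(\sigma)\ge N^{3/4-\gamma-O(\epsilon)}.\tag{8.5}$$
It remains to show that $\Sigma>0$ with probability $1-o(1)$.

By (8.3), $\Phi_z$ is a function of $\Xi_z\in\mathbf C^2$. It is supported within $o(1)$ of the origin and is smooth on the scale $N^{-1/2+\gamma-O(\epsilon)}$. Its integral over $\mathbf C^2$ is $I_z=N^{-3/2+4\gamma+O(\epsilon)}$.

Consider $\Xi_z$, or the pair $(\Xi_z,\Xi_w)$ with $|z-w|\ge N^{-1/2+\gamma/2}$. Each is a sum of independent vectors with coefficients at most $N^{-1/2+O(\epsilon)}$. By (8.4) and its real counterpart, the covariance is that of a standard complex Gaussian vector, up to $o(1)$.

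The characteristic function therefore converges locally uniformly to the Gaussian one. It is bounded by $e^{-c|v|^2}$ at frequencies $|v|\le N^{1/2-C\epsilon}$. Beyond these frequencies, the Fourier transforms of $\Phi_z$ and $\Phi_z\Phi_w$ are $O(N^{-D})$ in $L^1$. Fourier inversion gives, uniformly,
$$\mathbf E\Phi_z=(\pi^{-2}+o(1))I_z,\qquad\mathbf E\Phi_z\Phi_w=(\pi^{-4}+o(1))I_zI_w.$$
In particular, $\mathbf E\Sigma\ge N^{2\gamma-O(\epsilon)}$.

Now consider close pairs. Every $w$ with $\Phi_w>0$ has an eigenvalue within distance $2N^{-3/4}$, and each eigenvalue serves $O(1)$ lattice points. By Proposition 4.2, the sum of $\Phi_w$ over $|w-z|\le N^{-1/2+\gamma/2}$ is $O_\prec(N^\gamma)$. Thus
$$\operatorname{Var}\Sigma\le o\big((\mathbf E\Sigma)^2\big)+N^{\gamma+\xi}\,\mathbf E\Sigma+N^{-D}=o\big((\mathbf E\Sigma)^2\big).$$
By Chebyshev's inequality, (8.5) holds with probability $1-o(1)$. As $\gamma$ is arbitrary, Theorem 2.3(i) follows. $\square$
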